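\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Ha}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[The optimal quantitative Alexandrov inequality in 3D]{The optimal quantitative Alexandrov inequality in 3D: best constants without a perimeter bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

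\begin{document}

\begin{abstract}
We determine the least $L^2$-oscillation of the mean curvature among sets in $\R^3$ with a given isoperimetric ratio. The formula holds up to a universal factor for every ratio, and it is asymptotically exact whenever the least oscillation is small. It gives a quantitative Alexandrov inequality for all bounded $C^2$-regular sets, with no perimeter bound, any number of tangent bubbles, and best possible leading constants.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the stability of the Alexandrov theorem, by which a bounded regular set with constant mean curvature is a union of equal balls. Julin and Niinikoski \cite{JN} proved a non-sharp quantitative version under a perimeter bound. Motivated by volume preserving flows, Julin, Morini, Oronzio and Spadaro \cite[Theorem 1.1]{JMOS} then found the sharp exponent in $\R^3$ below the perimeter of two balls:
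\begin{equation}\label{JMOS}
P(E)-P(B_1)\le C(\delta_0)\|H_E-\bar H_E\|^2_{L^2(\pa E)}\quad\text{if }\ |E|=|B_1|,\ \ P(E)\le4\pi\sqrt[3]2-\delta_0 .
\end{equation}
Here $H_E$ is the sum of the principal curvatures and $\bar H_E$ is its average over $\pa E$. We remove the perimeter bound altogether, find the optimal form of the inequality on the whole range, and compute its leading constants.

\subsection{The optimal inequality}
By a \emph{regular set} we mean a nonempty bounded open set $E\subset\R^3$ with $C^2$ boundary. We use the scaling invariant quantities
\[
Q(E)=\frac{P(E)^3}{36\pi|E|^2},\qquad D(E)=\int_{\pa E}(H_E-\bar H_E)^2\,d\Ha^2 .
\]
A union of $N$ disjoint equal balls has $Q=N$ and $D=0$. The best inequality between the two quantities is $D\ge\A(Q)$, where
\[
\A(q)=\inf\{D(E):\ E\text{ regular},\ Q(E)=q\},\qquad q\ge1 .
\]
For $N\in\N$ and $0<s<1$ we set $\Psi(N)=0$ and
\[
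\Psi(N+s)=16\pi\min\Big\{\frac{1-s}3,\ \psi_N(s)\Big\},\qquad
\psi_N(s)=\begin{cases}\dfrac{2s}3,&N=1,\\[2mm] \sin^2\Big(\dfrac\pi{2N}\Big)\dfrac{s}{\log(N/s)},&N\ge2.\end{cases}
\]
The main result says that this function describes $\A$.

\begin{theorem}\label{t:main}
There is a universal constant $C$ such that every regular set satisfies
\begin{equation}\label{main}
\Psi(Q(E))\le C\,\|H_E-\bar H_E\|^2_{L^2(\pa E)} .
\end{equation}
Conversely, $\A(q)\le C\Psi(q)$ for all $q\ge1$. Moreover,
\begin{equation}\label{exact}
\frac{\A(q)}{\Psi(q)}\to1\qquad\text{as }\ \Psi(q)\to0,\quad q\notin\N .
\end{equation}
\end{theorem}

The limit \eqref{exact} covers both sides of every integer, and also $q\to\infty$ with arbitrary fractional part. The three expressions in $\Psi$ come from three families of almost optimal sets: a slightly deformed ball, disjoint balls with slightly different radii, and straight chains of balls joined by necks whose radii follow a sine profile. The chains show that just above the perimeter of $N\ge2$ balls an estimate of the form \eqref{JMOS} fails, by exactly one logarithm. On the interval $1\le q<2$ we recover \eqref{JMOS} together with the behavior of its best constant.

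\begin{corollary}\label{c:best}
Let $\delta_*=4\pi(\sqrt[3]2-1)$. The best constant $C(\delta_0)$ in \eqref{JMOS} satisfies
\[
\lim_{\delta_0\uparrow\delta_*}C(\delta_0)=\frac18,\qquad \lim_{\delta_0\downarrow0}\delta_0\,C(\delta_0)=\frac{\pi(\sqrt[3]2-1)}{\sqrt[3]4}.
\]
\end{corollary}

Estimates with the sharp exponent were proved for nearly spherical sets in \cite{KM,MPS} and for planar sets in \cite{JMPS}. Besides \cite{JMOS}, the results closest to ours are two recent ones. Bi and Zhou \cite{BZ} obtain a linear $W^{2,2}$-estimate for a conformal parametrization under the hypotheses of \eqref{JMOS} when $D$ is small. Figalli and Zhang \cite{FZ} prove the analogue of \eqref{JMOS} in every dimension for sets of small excess. Both concern a single bubble. Several bubbles are allowed in \cite{CM,DMMN,JN,San}, where the perimeter is bounded and the conclusion is either qualitative or has a non-sharp exponent. Our result is confined to dimension three, and the constant $C$ in \eqref{main}, unlike those in \eqref{exact}, is not explicit.

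\subsection{Bubbling without a perimeter bound}
Theorem \ref{t:main} follows from an estimate which is uniform in the number of bubbles.

\begin{theorem}\label{t:bub}
For every $\eta>0$ there is $\delta>0$ with the following property. Let $E$ be a regular set with $0<QD\le\delta$, where $Q=Q(E)$ and $D=D(E)$. Then $\bar H_E>0$. If $E$ is scaled so that $\bar H_E=2$, there are points $x_1,\dots,x_n$ at mutual distance at least $2-\eta$ such that $\bigcup_iB_{1-\eta}(x_i)\subset E\subset\bigcup_iB_{1+\eta}(x_i)$ and
\begin{equation}\label{twosided}
-(1+\eta)\frac{3D}{16\pi}\le Q-n\le(1+\eta)\begin{cases}\dfrac{3D}{32\pi},&n=1,\\[3mm]\dfrac{D}{16\pi\sin^2(\pi/2n)}\log\dfrac1{nD},&n\ge2.\end{cases}
\end{equation}
\end{theorem}

The product $QD$ cannot be replaced by $Q^\alpha D$ with $\alpha<1$, see Remark \ref{r:QD}.

The proof does not use \eqref{JMOS} or conformal geometry. Its starting point is that the part of $\pa E$ which is visible from a plane, or from a point, is a supersolution of a mean curvature equation. Viewed from planes, this gives local area bounds and then closeness to balls. This step adapts the positive flux and area estimates for constant mean curvature surfaces of Korevaar and Kusner \cite{KK}. Viewed from the center of a bubble, it gives an equation on $\Sp$ with a measure on the right hand side, which we treat by truncations and level sets in the manner of \cite{BG,Tal}. A different reduction to star-shaped sets is used in \cite{FZ}. The measure records the forces at the necks, familiar from \cite{KKS,Kap}, and the factor $\sin^2(\pi/2n)$ comes from a Wirtinger inequality for these forces.

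\subsection{Application: volume preserving MCF}
The best constants translate into explicit decay rates. No separation of the limiting balls is needed.

\begin{corollary}\label{c:flow}
Let the regular sets $(E_t)_{t\ge0}$ evolve smoothly with normal velocity $\bar H_{E_t}-H_{E_t}$. Then $Q(E_t)$ decreases to an integer $N$. If the flow is scaled so that $|E_t|=N|B_1|$, then as $t\to\infty$
\[
0\le P(E_t)-4\pi N\le\begin{cases}\exp\big(-(8-o(1))\,t\big),&N=1,\\ \exp\big(-(1-o(1))\sin(\tfrac\pi{2N})\sqrt{24\,t}\,\big),&N\ge2.\end{cases}
\]
\end{corollary}

\section{Notation and Preliminaries}

For a regular set $E$ we write $\Sigma=\pa E$, denote the outer normal by $\nu$, and set
\[
f=H_E-2,\qquad \eps=\|f\|_{L^2(\Sigma)},\qquad \F(E)=P(E)-2|E| .
\]
Constants $C,c$ are universal unless otherwise indicated. We omit the measure in an integral when it is the natural one. For $X\in C^1(\R^3;\R^3)$ the first variation formula reads
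\begin{equation}\label{fv}
\int_\Sigma(\dv^TX-2X\cdot\nu)=\int_\Sigma f\,X\cdot\nu .
\end{equation}
The functionals $\F$ and $Q$ are related by the identity
\begin{equation}\label{QF}
\frac{4\pi}3Q(E)-\F(E)=\frac{(P(E)-3|E|)^2(P(E)+6|E|)}{27|E|^2}\ge0 .
\end{equation}
Simon's monotonicity formula \cite{Sim2} gives, for $x\in\Sigma$, $0<r\le R$ and $0<\eta\le1$,
\begin{equation}\label{mono}
\frac{\Ha^2(\Sigma\cap B_r(x))}{r^2}\le(1+\eta)\frac{\Ha^2(\Sigma\cap B_R(x))}{R^2}+\frac C\eta\int_{\Sigma\cap B_R(x)}H_E^2 .
\end{equation}
In particular, if $\eps$ is small, then
\begin{equation}\label{dens}
\Ha^2(\Sigma\cap B_R(x))\ge cR^2\qquad\text{for }x\in\Sigma,\ R\le1 .
\end{equation}

\subsection{Varifolds}
We use Allard's compactness and regularity theorems for integral varifolds \cite{All,Sim1}. We also use the following theorem of Menne \cite[Theorem 1]{Men}: an integral varifold $V$ with locally bounded first variation is covered $\|V\|$-almost everywhere by countably many $C^2$ submanifolds, and on each of them its generalized mean curvature $\vec H$ agrees $\|V\|$-almost everywhere with the classical one. We need a known pointwise form of this result (see \cite[19.13]{Men2}) and include its short deduction.

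\begin{lemma}\label{l:menne}
Let $V$ be an integral $2$-varifold in $\R^3$ with bounded mean curvature and support $S$. For $\|V\|$-a.e.\ $x$ there is a $C^2$ surface $M\ni x$, with mean curvature $\vec H(x)$ at $x$, such that $\dist(y,M)=o(|y-x|^2)$ as $S\ni y\to x$.
\end{lemma}

\begin{proof}
For a.e.\ $x$, one of Menne's surfaces $M$ has the right mean curvature at $x$ and satisfies $\|V\|(B_r(x)\setminus M)=o(r^2)$. The signed distance from $M$ is $C^2$ near $x$. Hence $d=\dist(\cdot,M)$ satisfies $\Delta_Vd\ge-C_M\chi_{\{d>0\}}$ weakly there. The mean value inequality \cite[\S17]{Sim1} gives, for $y\in S\cap B_r(x)$,
\[
d(y)\le\frac C{r^2}\int_{B_r(y)}d\,d\|V\|+C_M\int_0^r\|V\|(B_\rho(y)\setminus M)\,\frac{d\rho}\rho .
\]
The last term is $o(r^2)$, since the area ratios are locally bounded. Thus $a(r)=r^{-2}\sup_{S\cap B_r(x)}d$ satisfies $a(r)\le o(1)a(2r)+o(1)$, and so $a(r)\to0$.
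\end{proof}

\subsection{Supersolutions}
For a function $u$ on $\R^2$ or $\Sp$ we write $W_u=\sqrt{1+|\nabla u|^2}$ and $Tu=\nabla u/W_u$, where $\nabla u$ is the pointwise gradient. We often use that
\begin{equation}\label{elem}
1-\frac1{W_u}\le W_u-1\le\frac{|\nabla u|^2}{W_u},\qquad|\nabla u-Tu|\le W_u-1 .
\end{equation}
The next lemma is the usual passage from viscosity to distributional supersolutions (cf.\ \cite{Ish}), in a form which allows jumps.

\begin{lemma}\label{l:env}
Let $u$ be bounded and lower semicontinuous on $\R^2$ or $\Sp$, and let $U$ be open. Assume that $u$ is locally Lipschitz on an open set $O\subset U$ with $|U\setminus O|=0$, and that $\dv T\varphi(z)\le K$ whenever a $C^2$ function $\varphi$ touches $u$ from below at $z\in U$. Then for all open sets $U'\Subset U$ and $O'\Subset O$ there is a Lipschitz function $v$ with
\[
\inf u\le v\le u,\qquad v=u\ \text{ on }O',\qquad\dv Tv\le K\ \text{ in }\mathcal D'(U').
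\]
In particular $\dv Tu\le K$ in $\mathcal D'(U)$.
\end{lemma}

\begin{proof}
Let $v(z)=\inf_{z'}\{u(z')+\Lambda\dist(z,z')\}$. For large $\Lambda$ we have $v=u$ on $O'$, and for $z$ near $\overline{U'}$ the infimum is attained at some $z'\in U$. Let $I$ be the translation, or the rotation along a shortest geodesic, which takes $z$ to $z'$. It moves no point farther than $\dist(z,z')$. So if $\varphi$ touches $v$ from below at $z$, then $\varphi\circ I^{-1}-\Lambda\dist(z,z')$ touches $u$ from below at $z'$. Hence $v$ inherits the touching property.

For the same reason so do the functions $v_\delta(z)=\inf_{z'}\{v(z')+\dist(z,z')^2/\delta\}$. They are semiconcave. Therefore $\dv Tv_\delta\le K$ holds a.e., and also in distributions, because the singular part of $\nabla^2v_\delta$ is nonpositive. Since $\nabla v_\delta\to\nabla v$ wherever $v$ is differentiable, the inequality passes to $v$. The last claim follows by exhausting $U$ and $O$.
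\end{proof}

\section{A qualitative Alexandrov theorem without a perimeter bound}

We begin with an estimate based on the normal map, as in \cite{MR,JN}.

\begin{lemma}\label{l:dist}
Let $d=\dist(\cdot,\Sigma)$ and $0<\eta\le1\le R$. The points $y\in E$ with $d(y)\le R$ which have a nearest point in $\{H_E\le2-\eta\}$ form a set of measure at most $C\eta^{-2}R^3\eps^2$. If $\eps$ is small, then $d\le4$ in $E$ and $P(E)\le CQ(E)$.
\end{lemma}

\begin{proof}
Where $x$ is a nearest point of $x-t\nu(x)$, the Jacobian of $(x,t)\mapsto x-t\nu(x)$ is at most $(1-tH_E/2)^2$. This is at most $C\eta^{-2}R^2f^2$ if $H_E\le2-\eta$ and $t\le R$, which proves the first claim.

Suppose that a largest ball $B_R(y_0)\subset E$ has $R\ge4$. Then the nearest points of every $y\in B_{R/2}(y_0)$ satisfy $H_E\le2/d(y)\le1$. Hence $R^3\le CR^3\eps^2$, which is impossible for small $\eps$. So $d\le4$, and the Jacobian bound and \eqref{dens} give $|E|\le C(P(E)+\eps^2)\le CP(E)$. This is equivalent to the last claim.
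\end{proof}

The following lemma replaces the perimeter bound. Let $\Pi=\{x_3=0\}$ be transversal to $\Sigma$, and let $\nu'=(\nu_1,\nu_2)$. For $z\in\Pi$ put
\[
u(z)=\min\{|t|:(z,t)\notin E\}.
\]
By Sard's theorem, the points $z\in E\cap\Pi$ whose vertical line is transversal to $\Sigma$ form an open set $O$ of full measure in $E\cap\Pi$. On $O$ the function $u$ is locally the minimum of two $C^2$ functions. If $\hat z=(z,\pm u(z))\in\Sigma$ realizes the minimum, then $Tu(z)=-\nu'(\hat z)$ a.e.

\begin{lemma}\label{l:flux}
For every $\zeta\in C^1_c(\Pi)$,
\begin{equation}\label{flux}
\Big|\int_{\Sigma\cap\Pi}\zeta|\nu'|\,d\Ha^1+\int_{E\cap\Pi}(Tu\cdot\nabla\zeta-2\zeta)\Big|\le3\|f\|_{L^1(\Sigma)}\sup|\zeta| .
\end{equation}
Consequently, for all $x\in\R^3$ and $r\le1$,
\begin{equation}\label{area}
\Ha^2(\Sigma\cap B_r(x))\le\frac Cr|E\cap B_{3r}(x)|+Cr\|f\|_{L^1(\Sigma)} .
\end{equation}
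\end{lemma}

\begin{proof}
If $\varphi$ touches $u$ from below at $z\in E\cap\Pi$, then the graph of $\varphi$ or of $-\varphi$ touches $\Sigma$ from inside. Hence $\dv T\varphi(z)\le\max|H_E|$. By Lemma \ref{l:env}, $-\dv Tu$ is a measure on $E\cap\Pi$ with nonnegative singular part. Its density is computed on $O$ and equals $H_E(\hat z)$.

Next, $\limsup_{z\to z_0}|Tu(z)|\le|\nu'(z_0)|$ for $z_0\in\Sigma\cap\Pi$. This is trivial if $|\nu'(z_0)|=1$. Otherwise $\Sigma$ is a graph near $z_0$, and $\hat z\to z_0$. Testing with $\zeta\min\{1,\dist(\cdot,\Pi\setminus E)/\delta\}$ and letting $\delta\to0$, we find
\[
\Lambda(\zeta):=\int_{\Sigma\cap\Pi}\zeta|\nu'|\,d\Ha^1+\int_{E\cap\Pi}\big(Tu\cdot\nabla\zeta-H_E(\hat z)\zeta\big)\ge0\qquad\text{for }\zeta\ge0 .
\]
Thus $|\Lambda(\zeta)|\le\Lambda(1)\sup|\zeta|$ for every $\zeta$. The divergence theorem gives
\[
\int_{\Sigma\cap\Pi}|\nu'|\,d\Ha^1-2\Ha^2(E\cap\Pi)=\int_{\Sigma\cap\{x_3>0\}}f\nu_3 .
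\]
Since $\int_{E\cap\Pi}|f(\hat z)|\le\|f\|_{L^1}$, we obtain $\Lambda(1)\le2\|f\|_{L^1}$ and then \eqref{flux}.

For \eqref{area}, take a cut-off function $\zeta$ at scale $r$ and integrate \eqref{flux} over the parallel planes which meet $B_r(x)$. By the coarea formula this bounds $\int_{\Sigma\cap B_r(x)}(1-\nu_3^2)$. Now sum over the three coordinate directions.
\end{proof}

\begin{proposition}\label{p:comp}
Let $E_k$ be regular sets with $\|f_k\|_{L^1(\Sigma_k)}+\|f_k\|_{L^2(\Sigma_k)}\to0$. Then a subsequence converges in $L^1_{loc}$ to a union $\Omega$ of disjoint open unit balls, possibly none or infinitely many. Moreover $\Sigma_k\to\pa\Omega$ locally in the Hausdorff sense and as varifolds with multiplicity one.
\end{proposition}

\begin{proof}
By \eqref{area}, a subsequence of $\Sigma_k$ converges to an integral varifold $V$ with support $S$ and multiplicity $\theta$. By \eqref{dens}, $\Sigma_k\to S$ locally in the Hausdorff sense. We may assume that $E_k$ converges to a union $\Omega$ of components of $\R^3\setminus S$. Then \eqref{fv} gives $\theta\vec H=-2\nu_\Omega\chi_{\pa^*\Omega}$. By Lemma \ref{l:dist}, $d=\dist(\cdot,S)\le4$ in $\Omega$.

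\medskip\noindent\textbf{Step 1:} \emph{The multiplicity is one.}
The function $d_k=\dist(\cdot,\Sigma_k)$ is locally semiconcave in $E_k$. At a.e.\ $y\in E_k$, with nearest point $x$, it satisfies $\Delta d_k(y)\le\min\{-H_{E_k}(x),2/d_k(y)\}$. The first claim of Lemma \ref{l:dist} therefore yields $\Delta d\le-2$ in $\Omega$, in distributions and hence in the viscosity sense.

Suppose that a smooth domain $U\subset\Omega$ has a boundary point $x\in S$. Then $\dist(\cdot,\pa U)$ touches $d$ from below along a short inner normal segment at $x$. It follows that $H_U(x)\ge2$.

Now let $x$ be as in Lemma \ref{l:menne}. Near $x$ the set $S$ lies between two paraboloids, tangent at $x$, whose mean curvature vectors at $x$ are arbitrarily close to $\vec H(x)$. The limit of \eqref{area} shows that $\Omega$ has positive lower density at $x$. So $\Omega$ contains one of the two outer regions near $x$, and $|\vec H(x)|\ge2$.

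Hence $\theta(x)=1$ and $x\in\pa^*\Omega$ for a.e.\ $x\in S$. By Allard's theorem there is a dense, relatively open set $S_{reg}\subset S$, with $\Ha^2(S\setminus S_{reg})=0$, near which $\Omega$ is a smooth domain with mean curvature $2$. If $Y$ is a smooth unit extension of $\nu_\Omega$ near a regular point, the convergence of the areas and the divergence theorem give $\int_{\Sigma_k}|\nu_k-Y|^2\to0$ locally.

\medskip\noindent\textbf{Step 2:} \emph{Let a segment $(x,y)\subset\Omega$ meet $S_{reg}$ transversally at both ends. Then $\nu_\Omega(x)$ and $\nu_\Omega(y)$ are mirror images in the plane which bisects it.}
Take the segment vertical. Near its ends $S$ is given by two smooth graphs $a<b$ over a small disc $U$, and we must show that $\nabla(a+b)=0$ at the center. Suppose not, and shrink $U$ so that $\nabla(a+b)\ne0$ in $U$. After a vertical translation we may assume that $\{x_3=0\}$ is transversal to every $\Sigma_k$ and that the curve $\{a+b=0\}$ meets $U$.

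Let $u_k$ be the function of Lemma \ref{l:flux} for $E_k$, and let $u=\min\{b,-a\}$. By the Hausdorff convergence and the convergence of the normals, $Tu_k\to Tu$ in $L^1(U)$. So \eqref{flux} gives $\dv Tu=-2$ in $U$. But the normal component of $Tu$ jumps across the curve, because $(Tb-T(-a))\cdot\nabla(a+b)>0$. This is a contradiction.

\medskip\noindent\textbf{Step 3:} \emph{$\Omega$ is a union of unit balls.}
Fix $x\in S_{reg}$ and let $B=B_1(x-\nu_\Omega(x))$. Almost every ray from $x$ meets $S$ only at regular points and transversally. We call such rays generic. Suppose that a generic inward ray first returns to $S$ at $y$. We apply Step 2 to the segments $(x',y)$ with $x'\in S$ close to $x$. It shows that the gradient of
\[
x'\mapsto\frac{(x'-y)\cdot\nu_\Omega(y)}{|x'-y|^2}
\]
is normal to $S$. Thus near $x$ the set $S$ is a piece of a sphere through $y$. This sphere must be $\pa B$, so $y\in\pa B$.

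If $U$ is open and no generic ray meets $S\cap U$, then $S\cap U=\emptyset$. Otherwise $S_{reg}\cap U$ would be a piece of a cone with vertex $x$, which cannot have mean curvature $2$. Taking $U=B$ we obtain $B\subset\Omega$. On the other hand, every open cone of inward rays meets $S$, since $d\le4$ in $\Omega$. So every such cone contains a generic ray which returns to $S$. The return points are therefore dense in $\pa B$, and $\pa B\subset S$. Hence $B$ is a component of $\Omega$. Every component has a regular boundary point, and the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{t:bub}}

It suffices to consider a sequence $E=E_k$ with $0<QD\to0$ and to prove the conclusion with $\eta=o(1)$. We omit the index $k$. The contact set of $\Sigma$ with the boundary of its convex hull gives $\int_\Sigma(H_E)_+^2\ge16\pi$, so $\bar H_E>0$ once $D<16\pi$. We scale so that $\bar H_E=2$. Then $D=\eps^2$, and Lemma \ref{l:dist} gives $\|f\|_{L^1}^2\le CQD\to0$.

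Proposition \ref{p:comp} applies to every sequence of translates of $E$. Hence there are numbers $\tau\to0$, with $\tau^2\ge\eps$, and points $x_1,\dots,x_n$ such that
\begin{equation}\label{balls}
|x_i-x_j|\ge2-C\tau^2\quad(i\ne j),\qquad\bigcup_iB_{1-C\tau^2}(x_i)\subset E\subset\bigcup_iB_{1+C\tau^2}(x_i).
\end{equation}
Also $P(E)/n\to4\pi$ and $Q/n\to1$. The number $n$ may be unbounded. We put $B^i=B_{e^\tau}(x_i)$ and $\omega_i(x)=(x-x_i)/|x-x_i|$. A point lies in at most two of the balls $B^i$, and
\begin{equation}\label{opp}
\omega_i+\omega_j=o(1)\qquad\text{on }B^i\cap B^j,\ i\neq j.
\end{equation}

\subsection{The visible part of a bubble}
For $\omega\in\Sp$ let
\[
R_i(\omega)=\min\{r>0:x_i+r\omega\notin E\},\qquad u_i=\min\{\log R_i,\tau\}.
\]
Then $u_i\ge-C\tau^2$, and $u_i\le C\tau^2$ outside a set of measure $C\tau^2$, formed by directions which point almost to a neighboring center. If we replace $x_i$ by $x_i+y$ with $|y|\le K\tau^2$, then $\int_{\Sp}u_i\,\omega=-\frac{4\pi}3y+O(\tau^2)$, with a constant independent of $K$ for large $k$. The integral is continuous in $y$, because almost every ray is transversal to $\Sigma$. By Brouwer's theorem we may therefore assume, keeping \eqref{balls}, that $\int_{\Sp}u_i\,\omega=0$.

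The radial graph $r=e^\varphi$ has mean curvature $e^{-\varphi}(2/W_\varphi-\dv T\varphi)$. If $\varphi$ touches $u_i$ from below, then either this graph touches $\Sigma$ from inside or $\varphi$ has a local maximum. So Lemma \ref{l:env} applies on $U=\Sp$, with $O$ the set of transversal directions and with a constant depending on $E$. We obtain a Lipschitz function $v_i$, equal to $u_i$ on an open set $O_i\Subset O$, such that
\begin{equation}\label{eq}
-\dv Tv_i=b_i+g_i+\mu_i,\qquad b_i=\Big(2e^{v_i}-\frac2{W_{v_i}}\Big)\chi_{\{v_i<\tau\}},\qquad\mu_i\ge0 .
\end{equation}
Here $\mu_i$ is a measure, whose mass we denote by $|\mu_i|$. On $O_i$ we have set $g_i=e^{u_i}f(x_i+e^{u_i}\omega)\chi_{\{u_i<\tau\}}$. Outside $O_i$ the function $g_i$ is a negative constant which depends on $E$ but not on $O_i$.

The local size of the error is measured by
\[
\sigma_i=\max_je^{-|x_i-x_j|}\big(\|f\|_{L^2(\Sigma\cap B^j)}+|\mu_j|\big),\qquad\ell_i=\log(1/\sigma_i).
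\]
As $\eps>0$, the number $\sigma_i$ has a positive lower bound which does not depend on the sets $O_j$. We choose these sets so large that $|\Sp\setminus O_i|$, $\|g_i\|_{L^2(\Sp\setminus O_i)}$ and $|\int v_i\,\omega|$ are at most $\sigma_i^3$.

Over $O_i\cap\{u_i<\tau\}$ we have $g_i^2\,d\omega=f^2\,\nu\cdot\omega_i\,d\Ha^2$. Hence $\|g_i\|_{L^2}\le2\sigma_i$. By \eqref{opp} and the definition of $\sigma_i$,
\begin{equation}\label{sums}
\sum_i\|g_i\|_{L^2}^2\le(1+o(1))\eps^2+\sum_i\sigma_i^6,\qquad\sum_i\sigma_i^2\le C\eps^2+C\sum_i|\mu_i|^2 .
\end{equation}
Integrating \eqref{eq} and using $b_i\ge-C|v_i|$, we get $|\mu_i|\le C\tau^2$, and so $\sigma_i\le C\tau^2$. The numbers $\sigma_i$ of nearby bubbles are comparable.

\emph{All estimates below are uniform in $i$.} To prove such an estimate it is enough to take an arbitrary sequence $i=i_k$ and to verify it along a subsequence. We then put $x_i=0$, drop the index $i$, and assume that
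\[
E\to\Omega,\qquad g/\sigma\rightharpoonup\bar g\ \text{ in }L^2(\Sp),\qquad\mu/\sigma\overset*\rightharpoonup\bar\mu .
\]
We denote by $\PP\subset\Sp$ the finite set where $B_1$ touches the other balls of $\Omega$. Finally, $L=-\Delta_{\Sp}-2$.

\begin{lemma}\label{l:scalar}
Let $t_*=C_0\sigma\ell$, with $C_0$ a large universal constant. Let $w$ be the truncation of $v$ at the levels $\pm t_*$, and write $W=W_w$. Then
\begin{equation}\label{basic}
\|w\|_{L^4}\le C\sigma,\qquad|\{|v|\ge t_*\}|\le C|\mu|^2+o(\sigma^2),\qquad\int_{\Sp}(W-1)\le C\sigma^2\ell,
\end{equation}
and for all $\psi\in C^1(\Sp)$
\begin{equation}\label{lin}
\Big|\int_{\Sp}(\nabla w\cdot\nabla\psi-2w\psi-g\psi)-\int\psi\,d\mu\Big|\le C\|\psi\|_{C^1}\sigma^2\ell .
\end{equation}
Moreover $w/\sigma\to\bar w$ in $L^2$, where $L\bar w=\bar g+\bar\mu$. For every closed disc $U\subset\Sp$,
\begin{equation}\label{talenti}
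\int_U\Big(1-\frac1W\Big)\le\Big(\frac{\bar\mu(U)^2}{4\pi}+o(1)\Big)\sigma^2\ell .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1:} \emph{$\|v\|_{L^{3/2}}\le C\sigma$.}
Testing \eqref{eq} with $v$ and using $|v|\le\tau$ and \eqref{elem}, we find $\int|\nabla v|^2/W_v\le C\tau(\|v\|_{L^1}+\sigma)$. Since $|\{v=\tau\}|\to0$, it follows that
\[
\|\nabla v-Tv\|_{L^1}+\|b-2v\|_{L^1}=o(\|v\|_{L^{3/2}}+\sigma).
\]
So $Lv=g+\mu$ up to an error of this size in $(C^1)^*$. On the orthogonal complement of the linear functions, $L^{-1}$ maps $L^3$ into $C^1$. The claim follows by duality.

\medskip\noindent\textbf{Step 2:} \emph{Level sets.}
Let $m(t)=|\{|v|>t\}|$. We test \eqref{eq} with the odd function of $v$ which vanishes on $[0,t]$, equals $1$ on $[t+h,\infty)$ and is affine in between. This gives
\begin{equation}\label{level}
\frac1h\int_{\{t<|v|<t+h\}}\frac{|\nabla v|^2}{W_v}\le\phi(t):=|\mu|+\int_{\{|v|>t\}}(|b|+|g|)\le|\mu|+C\sigma m(t)^{1/3}+o(\sigma).
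\end{equation}
Fix $h=C_1\sigma$ with $C_1$ so large that $h\ge4\phi(0)$ and $m(h)\le\pi$. We have $|\nabla v|\le|Tv|+|\nabla v|^2/W_v$ and $|Tv|^2\le|\nabla v|^2/W_v$. So for $t\ge h$ the isoperimetric inequality and the coarea formula give
\[
\sqrt{m(t+h)}\le\frac1h\int_{\{t<|v|<t+h\}}|\nabla v|\le\phi(t)+\frac12\sqrt{m(t)} .
\]
By iteration, $\sqrt{m(t)}\le C\sigma+Ce^{-t/(C\sigma)}$, which bounds $\|w\|_{L^4}$. If $C_0$ is large, then $m\le C\sigma^2$ and $\phi\le|\mu|+o(\sigma)$ on $[t_*/3,\infty)$. A second iteration now gives $\sqrt{m(2t_*/3)}\le2|\mu|+o(\sigma)$. The last bound in \eqref{basic} follows from \eqref{level} with $t=0$ and $h=t_*$.

The estimate \eqref{lin} follows from \eqref{eq} and \eqref{basic}, because
\[
|\nabla w-Tv|+|b-2w|\le C\big(w^2+W-1+\chi_{\{|v|\ge t_*\}}\big).
\]
The operator $L^{-1}$ maps measures compactly into $L^{3/2}$, and $\int w\,\omega=o(\sigma)$. Hence $w/\sigma$ converges in $L^{3/2}$, and by \eqref{basic} also in $L^2$.

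\medskip\noindent\textbf{Step 3:} \emph{Proof of \eqref{talenti}.}
Fix $\eta>0$. By \eqref{basic}, $\|w\|_{W^{1,1}}\le C\sigma\sqrt\ell$. So there is a slightly larger disc $U'\supset U$, depending on $k$, with $\mu(U')\le(\bar\mu(U)+\eta/2)\sigma$ and $|v|\le t_0:=C_\eta\sigma\sqrt\ell$ on $\pa U'$. By \eqref{level}, the set $\{|v|\le t_0\}$ contributes at most $C\sigma t_0=o(\sigma^2\ell)$ to \eqref{talenti}.

For $t>t_0$ let $a(t)=|U'\cap\{|v|>t\}|\le m(t_0)=o(1)$. The test function in \eqref{level} may now be restricted to $U'$. So for a.e.\ $t>t_0$ the level set $\Gamma_t=U'\cap\{|v|=t\}$ satisfies
\[
\int_{\Gamma_t}|Tv|\,d\Ha^1\le\phi_0:=(\bar\mu(U)+\eta)\sigma,\qquad\Ha^1(\Gamma_t)^2\ge(4\pi-\eta)a(t).
\]
Put $s(a)=\min\{1,\phi_0/\sqrt{(4\pi-\eta)a}\}$. Then $\int_{\Gamma_t}(|Tv|-s(a(t)))\,d\Ha^1\le0$. For $s\in[0,1]$ the Cauchy--Schwarz inequality $\sqrt{1-s^2}+s|\nabla v|\le W_v$ can be written as
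\[
1-\frac1{W_v}\le1-\sqrt{1-s^2}+|\nabla v|\,(|Tv|-s).
\]
We integrate this with $s=s(a(|v|))$ over $U'\cap\{|v|>t_0,\ \nabla v\ne0\}$. The last term has nonpositive integral by the coarea formula. For each $\alpha$, the part of this set where $a(|v|)\le\alpha$ has measure at most $\alpha$. The integral is therefore at most
\[
\int_0^1\big(1-\sqrt{1-s(\alpha)^2}\big)\,d\alpha=\frac{\phi_0^2}{4\pi-\eta}\log\frac1{\phi_0}+O(\phi_0^2).
\]
Since $W\le W_v$ and $\eta$ is arbitrary, \eqref{talenti} follows.
\end{proof}

\subsection{The hidden part of the boundary}
Note that $t_*<\tau$ for large $k$. For each bubble we define
\[
G_i=\{\omega\in O_i:|v_i|<t_*,\ W<10\},\qquad\Sigma_i=\{x_i+e^{w_i(\omega)}\omega:\omega\in G_i\}\subset\Sigma .
\]
On $\Sigma_i$ we have $\nu\cdot\omega_i=1/W>1/10$ and $d\Ha^2=e^{2w}W\,d\omega$. By \eqref{opp} the sets $\Sigma_i$ are disjoint. We put
\[
\Sigma'=\Sigma\setminus\bigcup_i\Sigma_i,\qquad\beta_i=\Ha^2(\Sigma'\cap B^i).
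\]
For $U\subset\Sp$ let $\hat U=\{x_i+r\omega:\omega\in U,\ |\log r|<\tau\}$. If $\omega\in O_i$ satisfies $|v|<t_*$ and $W\ge10$, then the corresponding point of $\Sigma$ lies in $\Sigma'$, again by \eqref{opp}. Hence \eqref{basic} gives
\begin{equation}\label{bad}
|U\setminus G|\le\tfrac19\Ha^2(\Sigma'\cap\hat U)+C|\mu|^2+o(\sigma^2).
\end{equation}
Away from the contact points we estimate $\Sigma'$ as in Allard's Lipschitz approximation.

\begin{lemma}\label{l:away}
For every compact set $K\subset\Sp\setminus\PP$,
\[
\Ha^2(\Sigma'\cap\hat K)+\int_{G\cap K}|\nabla w|^2\le C_K\sigma^2+o(\beta).
\]
\end{lemma}

\begin{proof}
Let $\chi=\chi(\omega)$ be a cut-off function which equals $1$ near $K$ and vanishes near $\PP$. We regard it as a function on $\Sigma\cap B^i$. For large $k$ it has compact support there, and this support meets no $\Sigma_j$ with $j\ne i$. Let $\gamma=\sqrt{1-(\nu\cdot\omega)^2}$ and $h=(|x|^2-1)/2$. Then
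\begin{equation}\label{h}
|\nabla^Th|=|x|\gamma,\qquad-\Delta_\Sigma h=H_E\,x\cdot\nu-2=2(|x|-1)+f\,x\cdot\nu-2|x|(1-\nu\cdot\omega).
\end{equation}
We test with $\chi^2h$. We have $|h|\le C\tau$ and $\int_{\Sigma_i}h^2\le C\sigma^2$. On $\Sigma_i$ we also have $1-\nu\cdot\omega\le\gamma^2$, so that there the last term in \eqref{h} can be absorbed. We obtain
\begin{equation}\label{cacc}
\int_\Sigma\chi^2\gamma^2\le C_K(\sigma^2+\tau\beta).
\end{equation}
It remains to show that, for some $c>0$,
\begin{equation}\label{hidden}
\Ha^2(\Sigma'\cap\hat K)\le C\,\Ha^2(\{\chi=1,\ \gamma>c\})+C|\mu|^2+o(\sigma^2).
\end{equation}
Consider a point of $\Sigma'\cap\hat K$ which is the only point of $\Sigma\cap\hat K$ on its ray. Either $0\le\nu\cdot\omega\le1/10$ there, or $\nu\cdot\omega>1/10$ and its direction lies in $\{|v|\ge t_*\}\cup(\Sp\setminus O_i)$. By \eqref{basic}, such points are accounted for in \eqref{hidden}.

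Now let $x,x'\in\Sigma\cap\hat K$ lie on the same ray, and let $r=|x-x'|>0$. By Proposition \ref{p:comp} and \eqref{mono}, $\Ha^2(\Sigma\cap B_\rho(x))\le\frac54\pi\rho^2$ for all $\rho$ below a fixed radius. We claim that
\[
\Ha^2(\Sigma\cap B_{4r}(x)\cap\{\gamma>c\})\ge cr^2
\]
for some $c>0$ and all large $k$. Otherwise a subsequence of $(\Sigma-x)/r$ converges in $B_4$ to a stationary integral varifold of mass at most $20\pi$, all of whose tangent planes are orthogonal to the limit ray. It is thus a sum of parallel discs. By \eqref{dens} these include a disc through the origin and a disc at distance $1$ from it. Their total area is $31\pi$, a contradiction. The claim and Vitali's covering lemma give \eqref{hidden}.
\end{proof}

At the contact points we use a Pohozaev identity. For a smooth vector field $X$ and for $\omega\in\Sp$, $|t|\le1$, $\xi\perp\omega$, we write $W=\sqrt{1+|\xi|^2}$, $\nu=(\omega-\xi)/W$ and
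\[
\LL(\omega,t,\xi)=e^{2t}W\,\big(\dv X-\nu\cdot DX\nu-2X\cdot\nu\big)(e^t\omega).
\]
This is the integrand on the left of \eqref{fv} for a radial graph. Let $\LL^1$ be its first order Taylor polynomial in $(t,\xi)$ at $(0,0)$. Under an integral sign, both are evaluated at $(\omega,w,\nabla w)$. With $\psi(\omega)=X(\omega)\cdot\omega$ we have
\begin{equation}\label{taylor}
|\LL-\LL^1|\le C_X(t^2+W-1),\qquad\int_{\Sp}\LL^1=\int_{\Sp}(\nabla w\cdot\nabla\psi-2w\psi).
\end{equation}
The first relation holds because $\LL$ has linear growth in $\xi$. The second holds because $L$ is the linearization of the mean curvature at $\Sp$.

\begin{lemma}\label{l:poh}
We have $\ \displaystyle\beta+\int_G\frac{(W-1)^2}W=o(\sigma^2\ell)$.
\end{lemma}

\begin{proof}
Let $p\in\PP$ and let $x_j\to2p$. After a small rotation we may assume that $x_j\in\R p$. Let $z=z(x)$ be the projection of $x$ onto $p^\perp$, and fix a small $\rho>0$. Near $p$ we take $X=\chi(|z|/\rho)\,z$, where $\chi\ge0$ equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. We cut $X$ off in the direction $p$ well inside the two balls, where there is no boundary.

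In this proof $C$ does not depend on $\rho$, and $\Err$ denotes any quantity bounded by
\[
C\rho\,\sigma^2\ell+o(\sigma^2\ell+\beta_i+\beta_j).
\]
Let $\beta^\circ$ be the area of the part of $\Sigma'$ near $p$ where $|z|<2\rho$. There $\dv^TX=1+(\nu\cdot p)^2\ge1$. So Lemma \ref{l:away}, applied to both bubbles, gives
\begin{equation}\label{p1}
\int_{\Sigma'}(\dv^TX-2X\cdot\nu)\ge(1-C\rho)\beta^\circ+\Err .
\end{equation}

Consider now either of the two bubbles, and let $U\subset\Sp$ be the cap $\{|z(\omega)|<\rho\}$ around its contact point. We have $\psi=\chi|z|^2\ge0$ and $\|\psi\|_{C^1}\le C\rho$. Since $\mu\ge0$, \eqref{lin} and \eqref{taylor} give
\begin{equation}\label{p2}
\int_{\Sp}\LL^1\ge\int_{\Sp}g\psi+\Err .
\end{equation}
The coefficient of $\xi$ in $\LL^1$ is $(DX+DX^T)\omega+2X$. It is $O(\rho)$, because $|DX|\le C$ and $DXp=DX^Tp=0$. Hence, for large $k$,
\[
\LL^1\le2+C\rho+C\rho(W-1)\ \text{ on }U,\qquad\LL^1\le C+C\rho(W-1)\ \text{ on }\Sp,
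\]
and $\LL^1$ vanishes outside the cap $\{|z|\le3\rho\}$. By \eqref{bad}, \eqref{basic} and Lemma \ref{l:away},
\begin{equation}\label{p3}
\int_{\Sp\setminus G}\LL^1\le\tfrac14\beta^\circ+\Err .
\end{equation}
For $\omega\in U$ and small $t$ we have explicitly
\[
\LL=e^{2t}\Big(W+\frac{((\omega-\xi)\cdot p)^2}W-2e^tz(\omega)\cdot(\omega-\xi)\Big),
\]
with $(\omega\cdot p)^2=1-O(\rho^2)$ and $|\xi\cdot p|\le\rho|\xi|$. So if $W<10$, then
\[
\LL-\LL^1=\frac{(W-1)^2}W+O(\rho|\xi|^2+|t||\xi|+t^2).
\]
By \eqref{basic}, $\|\nabla w\|_{L^2(G)}\le C\sigma\sqrt\ell$. Using \eqref{taylor} and Lemma \ref{l:away} outside $U$, we conclude that
\begin{equation}\label{p4}
\int_G(\LL-\LL^1)=\int_{G\cap U}\frac{(W-1)^2}W+\Err .
\end{equation}

Over $G$ we have $fX\cdot\nu\,d\Ha^2=g\,(\psi+O(|w|+|\nabla w|))\,d\omega$. On $\Sigma'$ and on $\Sp\setminus G$ we use the Cauchy--Schwarz inequality and \eqref{bad}. It follows that $\int_\Sigma fX\cdot\nu$ equals the sum of the two integrals $\int g\psi$, up to
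\[
C\sigma\big(\sigma\sqrt\ell+\sqrt{\beta_i+\beta_j}\,\big)=\Err .
\]
We insert this and \eqref{p1}--\eqref{p4}, for both bubbles, into \eqref{fv}. The result is
\[
\Big(\frac12-C\rho\Big)\beta^\circ+\int_{G_i\cap U}\frac{(W-1)^2}W\le\Err .
\]
We add these inequalities over $p\in\PP$ and use Lemma \ref{l:away} on the rest of the sphere.

Finally, choose $i$ to maximize $\Theta=\big(\beta_i+\int_{G_i}(W-1)^2/W\big)/(\sigma_i^2\ell_i)$. Then $\beta_j\le C\Theta\sigma_i^2\ell_i$ for the neighboring bubbles, and we obtain $\Theta\le C\rho+o(1+\Theta)$. As $\rho$ is arbitrary, $\Theta\to0$.
\end{proof}

Let $A_i=\{x_i+r\omega:0\le r<e^{w_i(\omega)}\}$. By \eqref{basic}, \eqref{bad} and Lemma \ref{l:poh},
\begin{equation}\label{walls}
\beta_i+\Ha^2(\pa A_i\setminus\Sigma_i)\le C\sigma_i^2\ell_i .
\end{equation}
The integer valued function $\chi_E-\sum_j\chi_{A_j}$ vanishes on $B_{1/2}(x_i)$. By \eqref{walls}, its total variation in $B_2(x_i)$ is at most $C\sigma_i^2\ell_i$. The Sobolev inequality gives
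\begin{equation}\label{vol}
\int_{B_2(x_i)}\Big|\chi_E-\sum_j\chi_{A_j}\Big|\le C(\sigma_i^2\ell_i)^{3/2}=o(\sigma_i^2).
\end{equation}

\subsection{The forces at the necks}
We write $i\sim j$ if $i\ne j$ and $B^i\cap B^j\ne\emptyset$, and we put $p_{ij}=(x_j-x_i)/|x_j-x_i|$. Let $\Delta_{ij}=\Delta_{ji}$ be a disc of radius $1/2$ orthogonal to $p_{ij}$, centered within $\tau^2$ of $(x_i+x_j)/2$, whose plane is transversal to $\Sigma$. By \eqref{balls}, these discs meet $\overline E$ only within distance $o(1)$ of their centers, and they cut $E$ into pieces $E_i\subset B^i$. We define
\[
\Phi_{ij}=\int_{\Sigma\cap\Delta_{ij}}\mathbf n\,d\Ha^1-2\Ha^2(E\cap\Delta_{ij})\,p_{ij}=-\Phi_{ji},
\]
where $\mathbf n$ is the outer conormal of $\Sigma\cap\pa E_i$. If $X$ is equal to a constant $X_j$ on each set $\overline E\cap\Delta_{ij}$, the divergence theorem gives
\begin{equation}\label{balance}
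\sum_{j\sim i}X_j\cdot\Phi_{ij}=\int_{\Sigma\cap\pa E_i}\dv^TX-2\int_{E_i}\dv X-\int_{\Sigma\cap\pa E_i}fX\cdot\nu .
\end{equation}

\begin{lemma}\label{l:force}
The measure $\bar\mu$ is concentrated on $\PP$. Let $r_{ij}=\Phi_{ij}-|\Phi_{ij}|p_{ij}$ and $M=\sqrt{nD}$. Then
\begin{equation}\label{sizes}
|r_{ij}|=o(\sigma_i),\qquad|\Phi_{ij}|\le C\sigma_i,\qquad\sigma_i\le CM,
\end{equation}
and
\begin{equation}\label{neck}
\int_{G_i}(W-1)\le\frac{\ell_i}{4\pi}\sum_{j\sim i}|\Phi_{ij}|^2+o(\sigma_i^2\ell_i).
\end{equation}
\end{lemma}

\begin{proof}
Let $X$ be smooth and constant near each point of $\PP$. The first two integrals in \eqref{balance} involve only the region away from $\PP$. By \eqref{walls} and \eqref{vol} we may compute them on $\pa A_i$ and $A_i$, with an error $o(\sigma)$. Together they are therefore equal to $\int_{\Sp}\LL+o(\sigma)$. The last integral is $\int g\psi+o(\sigma)$ by the Cauchy--Schwarz inequality. So \eqref{taylor} and \eqref{lin} give
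\[
\sum_{j\sim i}X_j\cdot\Phi_{ij}=\sigma\int X(\omega)\cdot\omega\,d\bar\mu+o(\sigma).
\]
Fields which vanish near $\PP$ show that $\bar\mu$ is concentrated on $\PP$. General fields then show that every atom $p$ is the limit of some $p_{ij}$, and that $\Phi_{ij}/\sigma\to\bar\mu(\{p\})p$ whenever $p_{ij}\to p$. This proves the first two claims in \eqref{sizes}. It also gives $|\mu_i|=\sum_j\Phi_{ij}\cdot p_{ij}+o(\sigma_i)$.

Now apply \eqref{flux} in the plane of $\Delta_{ij}$, with $\zeta$ supported in $\Delta_{ij}$ and equal to $1$ on $\overline E\cap\Delta_{ij}$. We get $\Phi_{ij}\cdot p_{ij}\le3\|f\|_{L^1}\le CM$. Hence $\max_i\sigma_i\le CM+o(\max_i\sigma_i)$, which gives the third claim.

Finally, $W-1=(1-1/W)+(W-1)^2/W$. We cover $\Sp$ by finitely many closed discs, each containing at most one atom, so that every atom lies in exactly one of them. Then \eqref{neck} follows from \eqref{talenti} and Lemma \ref{l:poh}.
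\end{proof}

The next lemma holds for any antisymmetric family $\Phi_{ij}$. Its sums over edges run over unordered pairs $i\sim j$.

\begin{lemma}\label{l:wirt}
Let $n\ge2$, $F_i=\sum_{j\sim i}\Phi_{ij}$ and $\lambda_n=4\sin^2(\pi/2n)$. Then
\[
\sum_{\rm edges}|\Phi_{ij}|^2\le\frac1{\lambda_n}\sum_i|F_i|^2+C\max|\Phi_{ij}|\sum_{\rm edges}|r_{ij}| .
\]
\end{lemma}

\begin{proof}
Fix a unit vector $e$, and orient each edge $i\to j$ so that $\varphi_{ij}=\Phi_{ij}\cdot e\ge0$. By removing directed cycles one at a time, we write the flow $\varphi$ as $\alpha+\kappa$. Here $\alpha,\kappa\ge0$, the flow $\kappa$ is divergence free, and the support of $\alpha$ has no directed cycle.

Number the vertices so that $\alpha$ flows forward, and let $S_l$ be the total flow of $\alpha$ out of the first $l$ vertices. Then $S_0=S_n=0$ and $S_l-S_{l-1}=F_l\cdot e$. The discrete Wirtinger inequality \cite{FTT} gives
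\[
\sum\alpha_{ij}^2\le\sum_lS_l^2\le\frac1{\lambda_n}\sum_l(S_l-S_{l-1})^2=\frac1{\lambda_n}\sum_l(F_l\cdot e)^2 .
\]
Since $\kappa$ is divergence free, $\sum\kappa_{ij}(x_j-x_i)\cdot e=0$. On an edge with $p_{ij}\cdot e<0$ we have $\kappa_{ij}\le\varphi_{ij}\le|r_{ij}|$. As $1\le|x_j-x_i|\le3$, it follows that $\sum\kappa_{ij}|p_{ij}\cdot e|\le C\sum|r_{ij}|$. Therefore
\[
\sum(\varphi_{ij}^2-\alpha_{ij}^2)\le2\sum\kappa_{ij}\big(|\Phi_{ij}||p_{ij}\cdot e|+|r_{ij}|\big)\le C\max|\Phi_{ij}|\sum|r_{ij}| .
\]
We conclude by summing over $e$ in an orthonormal basis.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:bub}]
It remains to prove \eqref{twosided}. We have $e^{2w}-\frac23e^{3w}=\frac13-w^2+O(|w|^3)$. So \eqref{vol} gives
\begin{equation}\label{energy}
\F(E)-\frac{4\pi n}3=\sum_i\Big(I_i-\int_{\Sp\setminus G_i}e^{2w_i}+o(\sigma_i^2)\Big)+\Ha^2(\Sigma'),
\end{equation}
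where
\[
I_i=\int_{G_i}e^{2w_i}(W-1)-\int_{\Sp}w_i^2 .
\]
In the same way, using also \eqref{basic} and \eqref{walls},
\begin{equation}\label{mink}
P(E)-3|E|=-\sum_i\Big(\int_{\Sp}w_i+o(\sigma_i)\Big).
\end{equation}

\noindent\textbf{Step 1:} \emph{The lower bound.}
Let $G^*=G\cap\{|\nabla w|\le\sqrt\sigma\}$. By \eqref{basic} and \eqref{walls}, $\int_{\Sp\setminus G^*}|\nabla w|\le C\sigma^{3/2}\ell=o(\sigma)$. Hence $\chi_{G^*}\nabla w/\sigma\to\nabla\bar w$ in distributions, and
\begin{equation}\label{lsc}
\liminf\frac1{\sigma^2}\int_{G^*}|\nabla w|^2\ge\int_{\Sp}|\nabla\bar w|^2 .
\end{equation}
If $\bar\mu\ne0$, then $\bar\mu$ has an atom. In that case $\bar w\notin H^1$ and $I/\sigma^2\to+\infty$. If $\bar\mu=0$, then $L\bar w=\bar g$. The eigenvalues of $L$ are $-2,0,4,10,\dots$, so that
\begin{equation}\label{spec}
-\frac14\|\bar g\|_{L^2}^2\le\frac12\int_{\Sp}(|\nabla\bar w|^2-2\bar w^2)\le\frac18\|\bar g\|_{L^2}^2 .
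\end{equation}
In both cases we obtain, for every fixed $K$,
\[
I_i\ge K|\mu_i|^2-\tfrac14\|g_i\|_{L^2}^2-o(\sigma_i^2).
\]
By \eqref{bad}, $\int_{\Sp\setminus G_i}e^{2w_i}\le\frac18\beta_i+C|\mu_i|^2+o(\sigma_i^2)$, while $\sum_i\beta_i\le2\Ha^2(\Sigma')$. We take $K=C+1$ and use \eqref{sums} to absorb the errors in \eqref{energy}. This gives
\[
\F(E)-\frac{4\pi n}3\ge-\Big(\frac14+o(1)\Big)D,
\]
and \eqref{QF} yields the first inequality in \eqref{twosided}.

\medskip\noindent\textbf{Step 2:} \emph{The upper bound for $n\ge2$.}
Constant fields in \eqref{balance} give $F_i=-\int_{\Sigma\cap\pa E_i}f\nu$. By Proposition \ref{p:comp}, $\int_{\Sigma\cap\pa E_i}(\nu\cdot e)^2\to4\pi/3$ for unit vectors $e$. Therefore $\sum_i|F_i|^2\le(\frac{4\pi}3+o(1))D$. Since $nM^2\le CD/\lambda_n$, Lemma \ref{l:wirt} and \eqref{sizes} yield
\[
\sum_{\rm edges}|\Phi_{ij}|^2\le\Big(\frac{4\pi}3+o(1)\Big)\frac D{\lambda_n} .
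\]
Recall that $M\to0$. By \eqref{sizes} we have $\sigma_i^2\ell_i\le CM^2\log(1/M)$ and $|\Phi_{ij}|^2\ell_i\le|\Phi_{ij}|^2\log(1/M)+CM^2$. Each edge belongs to two bubbles. So \eqref{energy}, \eqref{neck} and Lemma \ref{l:poh} give
\[
\F(E)-\frac{4\pi n}3\le\Big(\frac1{2\pi}\sum_{\rm edges}|\Phi_{ij}|^2+o(nM^2)\Big)\log\frac1M\le(1+o(1))\frac D{3\lambda_n}\log\frac1{nD} .
\]
By \eqref{mink}, the right hand side of \eqref{QF} is at most $CnM^2$, which is of lower order. The claim follows.

\medskip\noindent\textbf{Step 3:} \emph{The upper bound for $n=1$.}
Now $\PP=\emptyset$, so $\bar\mu=0$ and $\sigma=(1+o(1))\eps$. Lemma \ref{l:away} and \eqref{cacc} hold with $K=\Sp$ and $\chi=1$, and they give $\beta+\int_\Sigma\gamma^2\le C\sigma^2$. We test \eqref{h} with $h$ once more. The last term of \eqref{h}, and the integral of its right hand side against $h$ over $\Sigma'$, contribute $O(\tau\sigma^2)$. Hence
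\[
\frac1{\sigma^2}\int_\Sigma\gamma^2\to\int_{\Sp}(2\bar w^2+\bar g\bar w)=\int_{\Sp}|\nabla\bar w|^2 .
\]
By \eqref{lsc}, the integral of $\gamma^2$ outside the graph over $G^*$ is then $o(\sigma^2)$. So \eqref{hidden} gives $\beta=o(\sigma^2)$, and $I/\sigma^2$ tends to the middle term of \eqref{spec}. Therefore $\F(E)-\frac{4\pi}3\le(\frac18+o(1))D$.

Finally, $\int_\Sigma f=0$ implies $\int\bar g=0$, and so $\int\bar w=0$. By \eqref{mink}, the right hand side of \eqref{QF} is $o(D)$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

We first construct the chains.

\begin{proposition}\label{p:chain}
For every $\eta>0$ there is $\delta>0$ such that $\A(N+s)\le(1+\eta)\,16\pi\,\psi_N(s)$ whenever $N\ge2$, $0<s<1$ and $s/N\le\delta$.
\end{proposition}

\begin{proof}
We prove the bound with $C\eta$ in place of $\eta$. By approximating $1-(1-r^2)^{3/2}$, we find $r_0>0$ and a smooth nondecreasing function $\vartheta$ such that $\vartheta=0$ on $[0,r_0]$, $\vartheta=1$ on $[1-r_0,\infty)$ and
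\[
\int_0^1\frac{\vartheta'(r)^2}{r\sqrt{1-r^2}}\,dr\le3(1+\eta).
\]
In the rest of this proof, constants other than the factor in $C\eta$ may depend on $\vartheta$. For small $a,b\ge0$ put
\[
\alpha(r)=a+(b-a)\vartheta(r),\qquad c(r)=r+\alpha(r)/r .
\]
Then $\{c<1\}=(r_-,r_+)$, with $r_-=a+O(a^2)$ and $r_+=1-b+O(b^2)$. Consider the surface of revolution over $r_-<r<r_+$ with $dx_3/dr=c/\sqrt{1-c^2}$. Its mean curvature is $(rc)'/r=2+\alpha'/r$. Thus it contributes at most $6\pi(1+2\eta)(b-a)^2$ to $\int f^2$, if $a$ and $b$ are small. Its area minus twice the volume which it encloses around the axis is
\[
2\pi\int_{r_-}^{r_+}j\,dr,\qquad j=\frac{r(1-rc)}{\sqrt{1-c^2}}=r\sqrt{1-c^2}+\frac{\alpha c}{\sqrt{1-c^2}} .
\]
The function $J(a,b)=\int_{r_0}^{r_+}r\sqrt{1-c^2}\,dr$ is smooth near $(0,0)$, as one sees by taking $c$ as the variable. Hence
\[
\int_{r_0}^{r_+}j\,dr=J-a\,\pa_aJ-b\,\pa_bJ=J(0,0)+O(a^2+b^2).
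\]
On $(r_-,r_0)$ the identity $(1-rc)^2=(1-r^2)(1-c^2)+(c-r)^2$ gives
\[
j\ge\sqrt{r^2(1-r^2)+a^2}\ge r\sqrt{1-r^2}+\frac{a^2}{2\sqrt{r^2+a^2}} .
\]
Altogether,
\begin{equation}\label{half}
2\pi\int_{r_-}^{r_+}j\,dr\ge\frac{2\pi}3+\pi a^2\log\frac1a-C(a^2+b^2).
\end{equation}

Now let $t>0$ be small, $a_l=t\sin(\pi l/N)$ and $b_l=(a_{l-1}+a_l)/2$. For $l=1,\dots,N$ we stack the piece with parameters $(a_{l-1},b_l)$ and the mirror image of the piece with parameters $(a_l,b_l)$. Near each junction the two adjacent pieces belong to the same Delaunay surface. Since $a_0=a_N=0$, the ends are spherical caps. We obtain a regular set $E^t$. The ratio $Q(E^t)$ is continuous in $t$ and tends to $N$ as $t\to0$.

We have $\sum a_l^2=Nt^2/2$ and $\sum(a_l-a_{l-1})^2=2Nt^2\sin^2(\pi/2N)$. Since $D\le\int f^2$, the estimates above and \eqref{QF} give
\begin{equation}\label{chain}
D(E^t)\le6\pi(1+2\eta)Nt^2\sin^2\frac\pi{2N},\qquad Q(E^t)-N\ge\frac34Nt^2\Big(\log\frac1t-C\Big).
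\end{equation}
If $s/N$ is small, the intermediate value theorem provides $t$ with
\[
Q(E^t)=N+s,\qquad t^2\le(1+\eta)\frac{8s}{3N\log(N/s)} .
\]
The first inequality in \eqref{chain} then gives the claim.
\end{proof}

\begin{remark}\label{r:QD}
\rm For fixed small $t$ and $N\to\infty$, the sets $E^t$ satisfy $Q\le CN$ and $D\le C/N$, while their middle parts converge to an unduloid. Thus the smallness of $Q^\alpha D$ with $\alpha<1$ does not imply closeness to a union of balls.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t:main}]
\textbf{Step 1:} \emph{Lower bounds for $\A$.}
Consider a sequence of regular sets with $Q=N+s$, $0<s<1$, $D\le\Psi(Q)$ and $D\to0$. We claim that $\Psi(Q)\le(1+o(1))D$. Since $\Psi$ is bounded, this proves by contradiction both \eqref{main} and the lower bound in \eqref{exact}.

The Alexandrov theorem gives $D>0$. Since $\Psi(q)\le Cq^{-2}$, we have $QD\le C\sqrt D\to0$. So Theorem \ref{t:bub} applies, and $N/n\to1$ whenever $n\le N$. Passing to a subsequence, we are in one of three cases.

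If $n\ge N+1$, then $1-s\le n-Q\le(1+o(1))\frac{3D}{16\pi}$.

If $n=1$, then $N=1$ and $s\le(1+o(1))\frac{3D}{32\pi}$.

If $2\le n\le N$, then
\[
s\le Q-n\le(1+o(1))\frac D{16\pi\sin^2(\pi/2N)}\log\frac1{ND} .
\]
In particular $s/N\le C\,ND\log\frac1{ND}$. Hence $\log\frac1{ND}\le(1+o(1))\log(N/s)$, and so $16\pi\psi_N(s)\le(1+o(1))D$.

In each case the claim follows.

\medskip\noindent\textbf{Step 2:} \emph{Upper bounds for $\A$.}
Let $Y$ be a spherical harmonic of degree two with $\|Y\|_{L^2}=1$. The radial graph $r=1+tY$ has $D=16t^2+o(t^2)$ and $\frac{4\pi}3(Q-1)=2t^2+o(t^2)$. Thus $\A(1+s)\le(1+o(1))\frac{32\pi}3s$ as $s\to0$.

Next take $m=N+1$ distant balls with radii $1+t,1-t,1,\dots,1$. Their union satisfies
\[
Q=\frac{(m+2t^2)^3}{(m+6t^2)^2}=m-6t^2+O(t^4),\qquad D\le\int f^2=32\pi t^2 .
\]
Thus $\A(N+s)\le(1+o(1))\frac{16\pi}3(1-s)$ as $s\to1$, uniformly in $N$.

Suppose now that $\Psi(N+s)\to0$. If the minimum in $\Psi$ is attained by the first entry, then $s\to1$. If it is attained by the second, then $s/N\to0$. So these two examples and Proposition \ref{p:chain} complete the proof of \eqref{exact}. They also give $\A\le2\Psi$ where $\Psi$ is small. On the remaining bounded range of $q$ the function $\Psi$ is bounded from below, and ellipsoids show that $\A$ is bounded from above.
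\end{proof}

\begin{proof}[Proof of Corollary \ref{c:best}]
If $|E|=|B_1|$, then $P(E)=4\pi Q(E)^{1/3}$. So $C(\delta_0)$ is the supremum of $4\pi(q^{1/3}-1)/\A(q)$ over those $q>1$ for which $\delta:=4\pi(\sqrt[3]2-q^{1/3})\ge\delta_0$. By Theorem \ref{t:main} this quotient is locally bounded on $(1,2)$ and tends to $1/8$ as $q\to1$. As $q\uparrow2$,
\[
\A(q)=(1+o(1))\frac{16\pi}3(2-q)=(4\sqrt[3]4+o(1))\,\delta .
\]
Both limits follow.
\end{proof}

\section{Application to the volume preserving flow}

\begin{proof}[Proof of Corollary \ref{c:flow}]
Along the flow the volume is constant and $P'=-D$. Hence $Q'=-3QD/P$. The function $\Psi$ is continuous and vanishes only at the integers, so \eqref{main} forces $Q$ to decrease to an integer $N$. With the chosen scaling, $Q/P\to1/(4\pi)$. As long as $s=Q-N$ is positive, \eqref{exact} gives
\[
s'\le-(8-o(1))\,s\quad\text{if }N=1,\qquad s'\le-(12-o(1))\sin^2\Big(\frac\pi{2N}\Big)\frac s{\log(1/s)}\quad\text{if }N\ge2 .
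\]
We integrate these inequalities and use $0\le P-4\pi N\le\frac{4\pi}3s$.
\end{proof}

\end{document}
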